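# A Wegner estimate for Schrödinger operators with Poisson impurities (Hölder continuity of the density of states at all energies)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Schrödinger operators on $\mathbb R^d$, $d\ge2$, with identical repulsive impurities placed at the points of a Poisson process. The model has no random coupling constants, so the classical proofs of the Wegner estimate do not apply. We prove a Wegner estimate which holds at all energies and intensities, is linear in the volume, and has any Hölder exponent $\alpha<1$. It covers every radial, non-negative, compactly supported Lipschitz impurity potential and a class of non-radial ones, with an arbitrary bounded Lipschitz background. In particular, the integrated density of states is locally Hölder continuous of every order smaller than one. The proof integrates by parts in the positions of the Poisson points, after localizing on configurations where the Malliavin derivative of the eigenvalues has a sign.

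**Key words:** Poisson Hamiltonian, Wegner estimate, Integrated density of states, Malliavin calculus, Unique continuation

**Contents.** 1 Introduction. 2 Main results. 3 Malliavin calculus. 4 Proofs. 5 Appendix.

## 1 Introduction

The object of this paper is the random Schrödinger operator
$$H=-\Delta+V_0(x)+\sum_{X\in\Pi}u(x-X)\qquad\text{on }L^2(\mathbb R^d),\quad d\ge2,\tag{1}$$
where $\Pi$ is a Poisson point process of intensity $\lambda>0$, $V_0$ is a deterministic background, and $u\ge0$ is the potential of one impurity. We require some regularity and a condition on $u$ near the edge of its support (**Hypotheses 2.1 and 2.2**). The edge condition is automatic for radial $u$. This is the standard model of an amorphous medium, and we refer to [17], [19] for its basic theory.

A Wegner estimate [24] bounds the expected number of eigenvalues of a finite box in a short interval. For alloy type models it is proved by averaging over coupling constants, on which the operator depends monotonically; see [7] for an optimal form. The same method applies to Poisson points carrying random couplings [6]. In (1) only the positions are random, and moving an impurity raises the potential in one place and lowers it in another. For this reason the Wegner estimate for (1) has been a long-standing problem; see the discussions in [10] and [17].

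Several partial results are known. Tip [23] obtained absolute continuity of the integrated density of states for a special class of repulsive potentials. Localization was proved by Stolz [22] for $d=1$, and by Germinet, Hislop and Klein [10] at the bottom of the spectrum in every dimension. The latter work uses the method of Bourgain and Kenig [4], which replaces the Wegner estimate by a much weaker bound established scale by scale. That method gives a modulus of continuity equal to a negative power of $|\log\varepsilon|$, in the localized region [11]. Bourgain and Klein [5] obtained a modulus of this type at all energies, for bounded potentials and $d\le3$. For the random displacement model, a Wegner estimate is known near the bottom of the spectrum [15]. To our knowledge, no Hölder bound at all energies was known for (1) with $d\ge2$ and a general radial $u$.

Let $H_L$ be the Dirichlet restriction of $H$ to a cube of side $L$. We prove (see **Theorem 2.1**) that for every $\alpha<1$, uniformly for $E$ bounded above,
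$$\mathbb E\operatorname{Tr}\mathbf 1_{[E-\varepsilon,E+\varepsilon]}(H_L)\le CL^d\big(\varepsilon^\alpha+e^{-cL^d}\big).\tag{2}$$
For periodic $V_0$ we deduce (see **Theorem 2.2**) that the integrated density of states satisfies, locally uniformly,
$$|N_\lambda(E)-N_\lambda(E')|\le C|E-E'|^\alpha.\tag{3}$$
We do not reach $\alpha=1$. We also do not treat attractive impurities, or non-radial ones which violate the edge condition.

The strategy comes from the work of Qin [20] on Poisson driven equations, which builds on [1], [2], [3]. There one handles non-smooth test functions by integrating by parts in the continuous marks of the Poisson points, with smooth compactly supported weights. The formula is localized on the set where the Malliavin derivative is non-degenerate, and the remaining set is estimated separately. Optimizing the localization costs an arbitrarily small power. We follow this scheme with the positions of the impurities as marks.

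The new ingredient is the source of non-degeneracy. With positive probability, the impurities near a given site form a high barrier containing a closed ring of impurities. Pushing the ring outwards raises the potential on its outer side and lowers it inside. Since $\psi^2$ is strongly subharmonic in the barrier for every low energy eigenfunction $\psi$, the outer side dominates. Hence *all* low eigenvalues increase, whatever the rest of the configuration. This gives a Wegner estimate near such sites, and quantitative unique continuation extends it to the whole box.

We use several tools from earlier work: vector fields on the probability space [14], [15]; the spectral shift bound of [13]; and the combination of unique continuation with dominating cubes [18], [21]. The potential in (1) is unbounded, so we prove the unique continuation estimates that we need. They adapt the frequency function of [9] and, in the plane, an inequality of Dong [8].

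Section 2 contains the hypotheses, the theorems and examples. In Section 3 we set up the integration by parts, state two technical lemmas (**Lemmas 3.2 and 3.4**), and derive the theorems. These lemmas are proved in Section 4, and two deterministic estimates are left to the Appendix.

## 2 Main results

### 2.1 Basic notations and the main operator

We write $B(x,r)$ for the open ball, $B_r=B(0,r)$, and $Q_j=j+[0,1)^d$ for $j\in\mathbb Z^d$. The number of points of $\Pi$ in a set $A$ is $\Pi(A)$. Let
$$V=V_0+\sum_{X\in\Pi}u(\cdot-X).$$
For an integer $L\ge1$, $H_L$ is the operator $-\Delta+V$ on $\Lambda_L=(0,L)^d$ with Dirichlet conditions. Its eigenvalues are $E_k$, with real orthonormal eigenfunctions $\psi_k$. We put $\mathcal N_L(E)=\#\{k:E_k\le E\}$ and, for an interval $I$,
$$p_I(x)=\sum_{E_k\in I}\psi_k(x)^2 .$$
An energy $E_0\ge1$ is fixed throughout. Constants $C,c>0$ may depend on $d,\lambda,u,V_0,E_0$, and may change from line to line. They never depend on $L$, $E$, $\varepsilon$ or the configuration.

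### 2.2 Hypotheses

**Hypothesis 2.1 (Regularity and sign).** The function $u$ is Lipschitz, compactly supported, non-negative and not identically zero. The function $V_0$ is bounded and Lipschitz.

After a shift of the energy we may, and do, assume that $V_0\ge0$.

**Hypothesis 2.2 (Edge condition).** There are $\gamma>0$ and compactly supported Lipschitz functions $u_1,u_2$ with $u=u_1+\Delta u_2$ in the sense of distributions. For every unit vector $\nu$ there are $a_\nu,b_\nu\in\mathbb R^d$ and $c_\nu>0$ such that:

a) $a_\nu\cdot\nabla u_1\le0$ and $a_\nu\cdot\nabla u_2\le0$ a.e. on the half-space $\{x:(x-b_\nu)\cdot\nu>-\gamma\}$;

b) $a_\nu\cdot\nabla(u_1+u_2)\le-c_\nu$ a.e. in a neighbourhood of $b_\nu$.

*Remark.* When $u_2=0$, this says that each thin cap of the support has a direction along which $u$ decreases. The term $\Delta u_2$ allows all radial profiles, even those which oscillate up to the edge (Example 1).

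We assume $\gamma\le1$, and we fix $r_1\ge1$ such that $u,u_1,u_2$ are supported in $B_{r_1}$. By b), $|b_\nu|\le r_1$.

### 2.3 The Wegner estimate

**Theorem 2.1.** *Let $d\ge2$ and assume **Hypotheses 2.1 and 2.2**. For every $\alpha\in(0,1)$ there are $C,c>0$, depending also on $\alpha$, such that for all integers $L\ge1$, all $E\le E_0$ and all $\varepsilon\in(0,1]$,*
$$\mathbb E\operatorname{Tr}\mathbf 1_{[E-\varepsilon,E+\varepsilon]}(H_L)\le CL^d\big(\varepsilon^\alpha+e^{-cL^d}\big).$$

*Remark.* The last term cannot be removed. With probability at least $e^{-\lambda(L+2r_1)^d}$ no impurity reaches $\Lambda_L$, and on that event the spectrum is deterministic.

### 2.4 The integrated density of states

Suppose that $V_0$ is $\mathbb Z^d$-periodic. The integrated density of states $N_\lambda$ is the non-decreasing right-continuous function equal to $\lim_LL^{-d}\mathbb E\,\mathcal N_L(E)$ at its continuity points [19].

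**Theorem 2.2.** *Under the hypotheses of **Theorem 2.1**, with $V_0$ periodic, the following hold.*

*a) For every $\alpha\in(0,1)$, the bound (3) holds for all $E,E'\le E_0$.*

*b) If $\lambda'>0$ and $0<\delta=|\lambda-\lambda'|\le1/2$, then*
$$\sup_{E\le E_0}|N_{\lambda'}(E)-N_\lambda(E)|\le C\delta|\log\delta|^d.$$

Both theorems are proved in Section 3.3.

### 2.5 Some examples

**Example 1 (all radial potentials).** Let $u(x)=g(|x|)$ satisfy **Hypothesis 2.1**, and let $r_0=\max\operatorname{supp}g$. Put $W(s)=0$ for $s\ge r_0$ and
$$W(s)=\int_s^{r_0}t^{1-d}\int_t^{r_0}\sigma^{d-1}g(\sigma)\,d\sigma\,dt,\qquad0<s<r_0 .$$
Then $W\in C^2(0,\infty)$, $W'<0$ on $(0,r_0)$, and $\Delta[W(|x|)]=u(x)$ for $x\ne0$. Let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ on $[r_0/2,\infty)$. Set
$$u_2(x)=\chi(|x|)W(|x|),\qquad u_1=u-\Delta u_2 .$$
Both functions are Lipschitz, and $u_1=0$ outside $B_{r_0/2}$. **Hypothesis 2.2** holds with any $\gamma\le r_0/4$, $a_\nu=\nu$ and $b_\nu=(r_0-\gamma)\nu$.

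**Example 2 (arbitrary core).** We may add to the previous $u$ any Lipschitz function with compact support in $B_{r_0}$, provided the sum is non-negative. It suffices to include the new term in $u_1$ and to decrease $\gamma$.

**Example 3 (cubic support).** Let $u(x)=\prod_kg(x_k)$, where $g\in C^1(\mathbb R)$ is even, supported in $[-1,1]$, and $g'<0$ on $(0,1)$. Given $\nu$, choose signs $s_k$ with $s_k\nu_k=|\nu_k|$, and an index $i$ for which $|\nu_i|$ is largest. **Hypothesis 2.2** holds with $u_2=0$, $\gamma=1/(2d)$, $b_\nu=(1-\gamma)(s_k)_k$ and $a_\nu=s_ie_i$. Indeed, $s_ix_i>0$ on the part of the support lying in the half-space.

### 2.6 Preliminaries

Since $V\ge0$, the diagonal of the kernel of $e^{-H_L}$ is at most $(4\pi)^{-d/2}$. Hence
$$p_I\le C\quad\text{for }I\subset(-\infty,E_0+2],\qquad\mathcal N_L(E_0+2)\le CL^d.\tag{4}$$

We extend every eigenfunction $\psi=\psi_k$ to $\mathbb R^d$ by odd reflections in the faces of $\Lambda_L$. Let $\pi:\mathbb R^d\to\overline\Lambda_L$ be the folding map. It is $1$-Lipschitz, it fixes $\Lambda_L$, and it is an isometry on each reflected copy of $\Lambda_L$. Then
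$$\Delta\psi=q\psi\ \text{ on }\mathbb R^d,\qquad q=V\circ\pi-E_k.\tag{5}$$
As $q$ is Lipschitz, $\psi\in C^2\cap W^{3,p}_{\rm loc}$ for every finite $p$.

If $q\ge-E_0-2$, then $\Delta(\psi^2)\ge-2(E_0+2)\psi^2$. The local bound for subsolutions and the interior gradient estimate [12] give
$$\psi(x)^2\le C\int_{B(x,1/2)}\psi^2,\qquad|\nabla\psi(x)|\le C\Big(1+\sup_{B(x,1/4)}|q|\Big)\sup_{B(x,1/4)}|\psi|.\tag{6}$$
The first constant does not depend on an upper bound for $q$.

We also use the following result of Hundertmark, Killip, Nakamura, Stollmann and Veselić [13, Theorem 2]. Let $A$ be a Dirichlet Schrödinger operator on a cube with a bounded non-negative potential, and let $W\ge0$ be bounded with compact support. Let $\xi\ge0$ be the eigenvalue counting function of $A$ minus that of $A+W$. Then every bounded $g\ge0$ with compact support in $(-\infty,b]$ satisfies
$$\int g\,\xi\le K_1e^b+K_2\big(\log(1+\|g\|_\infty)\big)^d\|g\|_1 .$$
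The constants $K_1,K_2$ depend only on $d$, $\|W\|_\infty$ and the diameter of the support of $W$.

For $E\le E_0$ and $\varepsilon\le1$, let $I=[E-\varepsilon,E+\varepsilon]$. Choose a smooth function $F=F_{E,\varepsilon}$ such that
$$F=-1\text{ on }(-\infty,E-2\varepsilon],\qquad F=0\text{ on }[E+2\varepsilon,\infty),\qquad\frac{\mathbf 1_I}{4\varepsilon}\le F'\le\frac1\varepsilon .$$
With $A$ and $W$ as above, and $C$ depending also on $\|W\|_\infty$ and the diameter of its support, we get
$$0\le\operatorname{Tr}F(A+W)-\operatorname{Tr}F(A)=\int F'\xi\le C\log^d(e/\varepsilon).\tag{7}$$

## 3 Malliavin calculus

### 3.1 Abstract integration by parts framework

Fix $m\ge1$, a direction $a=(a_1,\dots,a_m)\in(\mathbb R^d)^m$ and a non-negative weight $\Theta\in C_c^\infty((\mathbb R^d)^m)$. For $x\in(\mathbb R^d)^m$ write $\delta_x=\sum_i\delta_{x_i}$.

Let $\Phi$ be a measurable function of a locally finite configuration $\omega$, such that $x\mapsto\Phi(\omega+\delta_x)$ is $C^1$ for each $\omega$. We define
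$$D\Phi(\omega,x)=\sum_{i=1}^ma_i\cdot\nabla_{x_i}\Phi(\omega+\delta_x),\qquad\mathcal D\Phi=\sum_X\Theta(X)\,D\Phi(\Pi-\delta_X,X).$$
The last sum runs over the $m$-tuples $X$ of distinct points of $\Pi$.

**Lemma 3.1.** *Suppose that $D\Phi(\omega,x)\ge0$ and $|\Phi(\omega+\delta_x)-\Phi(\omega)|\le K$ for all $\omega$ and all $x\in\operatorname{supp}\Theta$. Then*
$$\mathbb E\,\mathcal D\Phi\le\lambda^mK\,\|a\cdot\nabla\Theta\|_{L^1}.$$

*Proof.* We use the multivariate Mecke formula [16, Theorem 4.4], and then integrate by parts in $x$ with $\Pi$ fixed:
$$\mathbb E\,\mathcal D\Phi=\lambda^m\,\mathbb E\int\Theta(x)D\Phi(\Pi,x)\,dx=-\lambda^m\,\mathbb E\int a\cdot\nabla\Theta(x)\,\big[\Phi(\Pi+\delta_x)-\Phi(\Pi)\big]dx.\qquad\square$$

### 3.2 Malliavin calculus for the Poisson Hamiltonian

The first technical lemma provides a direction in which the derivative is non-degenerate.

**Lemma 3.2.** *There are $m\ge1$, $\delta_*>0$, $r_*\ge1$, vectors $a_1,\dots,a_m$ and points $y_1,\dots,y_m$, with $B(y_i,2\delta_*+r_1)\subset B_{r_*}$, which have the following property. Suppose that $|X_i-y_i|<2\delta_*$ for all $i$. Let $\psi$ be a real solution of $\Delta\psi=q\psi$ in $B_{r_*}$, where $q$ is Lipschitz and*
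$$q\ge\sum_{i=1}^mu(\cdot-X_i)-E_0-2 .$$
*Then*
$$-\sum_{i=1}^m\int a_i\cdot\nabla u(x-X_i)\,\psi(x)^2\,dx\ \ge\ \int_{B_1}\psi^2 .\tag{8}$$

The proof is given in Section 4.1.

Fix an integer $k_*\ge2r_*$. A *site* is a point $z\in k_*\mathbb Z^d$ such that $B(z,r_*)\subset\Lambda_L$. We call $z$ *active* if $\Pi$ contains distinct points $X_1,\dots,X_m$ with $|X_i-z-y_i|<\delta_*$ for all $i$. This event depends only on $\Pi\cap B(z,r_*)$. The sites are therefore active independently, with a common probability $p_*>0$.

**Proposition 3.3.** *For every site $z$ and every $I=[E-\varepsilon,E+\varepsilon]$ with $E\le E_0$ and $\varepsilon\le1$,*
$$\mathbb E\Big[\mathbf 1_{\{z\ \mathrm{active}\}}\int_{B(z,1)}p_I\Big]\le C\varepsilon\log^d(e/\varepsilon).\tag{9}$$

*Proof.* Take $\Phi=\operatorname{Tr}F(H_L)$, and let $a$ be given by **Lemma 3.2**. Choose $\Theta$ with support in $\{\max_i|x_i-z-y_i|<2\delta_*\}$ and equal to $1$ when this maximum is less than $\delta_*$. We use translates of one function for all $z$.

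The map $x_i\mapsto u(\cdot-x_i)$ is $C^1$ with values in $L^{2d}(\Lambda_L)$, and multiplication by a function in this space is bounded from $H_0^1$ to $L^2$. So the resolvent is $C^1$ in norm as a function of $x$. First order perturbation theory shows that $\Phi$ is $C^1$ in the positions, with
$$D\Phi(\omega,x)=-\sum_kF'(E_k)\sum_{i=1}^m\int a_i\cdot\nabla u(y-x_i)\,\psi_k(y)^2\,dy .$$
Here $E_k,\psi_k$ refer to the configuration $\omega+\delta_x$.

Only eigenvalues $E_k\le E_0+2$ contribute. Since $V_0$ and all the other impurities are non-negative, **Lemma 3.2**, translated by $z$, applies to each corresponding $\psi_k$. Thus
$$D\Phi(\omega,x)\ge\frac1{4\varepsilon}\int_{B(z,1)}p_I\ge0\qquad\text{for }x\in\operatorname{supp}\Theta .$$
If $z$ is active, at least one term of $\mathcal D\Phi$ has weight $1$. Hence
$$\mathcal D\Phi\ge\frac1{4\varepsilon}\mathbf 1_{\{z\ \mathrm{active}\}}\int_{B(z,1)}p_I .$$
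By (7), **Lemma 3.1** applies with $K=C\log^d(e/\varepsilon)$. $\square$

The second technical lemma controls the cost of the localization. For a constant $c_1>0$, chosen in its proof, we put
$$\ell=\log(1/\varepsilon),\qquad R=\lceil(\ell/c_1)^{1/d}\rceil,\qquad r=\sqrt d\,R .$$
Let $J=\{0,\dots,L-1\}^d$. We say that $j\in J$ is *dominating* for an extended eigenfunction $\psi$ if
$$\int_{B(j,6r)}\psi^2\le R^{d+1}\int_{Q_j}\psi^2.\tag{10}$$

**Lemma 3.4.** *There is $c_1>0$ such that, for every $\kappa>0$, one can find $\varepsilon_0>0$ with the following property. If $\varepsilon\le\varepsilon_0$ and $R\le L$, there are events $\mathcal G_j$, $j\in J$, with $\mathbb P(\mathcal G_j^c)\le3\varepsilon$. On $\mathcal G_j$, for every eigenfunction $\psi$ with eigenvalue at most $E_0+2$ for which $j$ is dominating, there is an active site $z$ such that $|z-j|\le r$ and*
$$\int_{Q_j}\psi^2\le\varepsilon^{-\kappa}\int_{B(z,1)}\psi^2 .\tag{11}$$

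The proof is given in Section 4.2.

### 3.3 Proofs of Theorems 2.1 and 2.2

**Proof of Theorem 2.1.** Take $\kappa=(1-\alpha)/2$ and put $\varepsilon_L=e^{-c_1L^d}$.

*Step 1.* Suppose that $\varepsilon_L\le\varepsilon\le\varepsilon_0$, so that $R\le L$. Let $\psi=\psi_k$ with $E_k\in I$.

The balls $B(j,6r)$, $j\in J$, overlap at most $CR^d$ times. Together they meet a bounded number of reflected copies of $\Lambda_L$. Hence
$$\sum_{j\in J}\int_{B(j,6r)}\psi^2\le CR^d .$$
The non-dominating cubes therefore carry mass at most $C/R$. After decreasing $\varepsilon_0$, this is at most $1/2$.

Each site is within distance $r$ of at most $CR^d$ indices $j$. So **Lemma 3.4** gives
$$\frac12\le\sum_{j\in J}\mathbf 1_{\mathcal G_j^c}\int_{Q_j}\psi^2+CR^d\varepsilon^{-\kappa}\sum_{z\ \mathrm{active}}\int_{B(z,1)}\psi^2 .$$

*Step 2.* We sum over the eigenvalues in $I$ and take expectations. We apply (4) to the first term and (9) to the second. This yields
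$$\mathbb E\operatorname{Tr}\mathbf 1_I(H_L)\le CL^d\big(\varepsilon+\ell^{d+1}\varepsilon^{1-\kappa}\big)\le CL^d\varepsilon^\alpha .$$

*Step 3.* For general $\varepsilon$, put $\varepsilon'=\max(\varepsilon,\varepsilon_L)$ and enlarge $I$ to $[E-\varepsilon',E+\varepsilon']$. If $\varepsilon'\le\varepsilon_0$ we use Step 2, and otherwise we use (4). In both cases the expectation is at most $CL^d(\varepsilon')^\alpha$. This proves the theorem, with $c=\alpha c_1$. $\square$

**Proof of Theorem 2.2.** For a), divide (2) by $L^d$ and let $L\to\infty$. This proves (3) for continuity points at distance at most $1$. Since $N_\lambda$ is monotone, and bounded on $(-\infty,E_0]$, the bound extends to all $E,E'\le E_0$.

For b), construct the process of larger intensity by adding to the other an independent Poisson process of intensity $\delta$. Let $H_L'$ correspond to $\lambda'$. We insert the additional points one at a time and apply (7), with $E_0+4$ in place of $E_0$. For $F=F_{E\pm2\varepsilon,\varepsilon}$ we obtain
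$$\big|\mathbb E\operatorname{Tr}F(H_L')-\mathbb E\operatorname{Tr}F(H_L)\big|\le C\delta(L+2r_1)^d\log^d(e/\varepsilon).$$
Now $-F_{E-2\varepsilon,\varepsilon}\le\mathbf 1_{(-\infty,E]}\le-F_{E+2\varepsilon,\varepsilon}$. Letting $L\to\infty$ and using a) gives
$$|N_{\lambda'}(E)-N_\lambda(E)|\le C\delta\log^d(e/\varepsilon)+N_\lambda(E+4\varepsilon)-N_\lambda(E-4\varepsilon)\le C\delta\log^d(e/\varepsilon)+C\varepsilon^{1/2}.$$
We conclude by taking $\varepsilon=\delta^2$. $\square$

## 4 Proofs

### 4.1 Non-degeneracy

We prove **Lemma 3.2** in four steps.

**Step 1 (one moving impurity).** Put $R_0=18r_1^2/\gamma$. For a unit vector $\nu$ and $j=1,2$, let
$$w_\nu^j=-a_\nu\cdot\nabla u_j,\qquad Y_\nu=R_0\nu-b_\nu .$$
Choose $\delta_\nu\in(0,\gamma/4]$ such that $w_\nu^1+w_\nu^2\ge c_\nu$ a.e. on $B(b_\nu,2\delta_\nu)$. We claim that, whenever $|X-Y_\nu|<\delta_\nu$,
$$w_\nu^j(x-X)\ge0\quad\text{for a.e. }x\notin B_{R_0-\gamma/2},\qquad j=1,2,\tag{12}$$
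$$(w_\nu^1+w_\nu^2)(x-X)\ge c_\nu\quad\text{for a.e. }x\in B(R_0\nu,\delta_\nu).\tag{13}$$

Both follow from the identity
$$x-R_0\nu=(x-X-b_\nu)+(X-Y_\nu),$$
which gives (13) at once. For (12), **Hypothesis 2.2** a) shows that, up to a null set, $w_\nu^j(x-X)<0$ implies $|x-X|\le r_1$ and $(x-X-b_\nu)\cdot\nu\le-\gamma$. Then $|x-R_0\nu|\le3r_1$ and $(x-R_0\nu)\cdot\nu\le-3\gamma/4$. Therefore
$$|x|^2\le R_0^2-\tfrac32R_0\gamma+9r_1^2=R_0^2-R_0\gamma<(R_0-\gamma/2)^2 .$$

**Step 2 (the ring).** By compactness, finitely many balls $B(R_0\nu_i,\delta_{\nu_i})$, $i\le m_0$, cover the sphere of radius $R_0$. They also cover a shell
$$\mathcal A=\{R_0-\eta<|x|<R_0+\eta\},\qquad0<\eta<\gamma/4 .$$
For $i\le m_0$ we set $y_i=Y_{\nu_i}$ and $a_i=a_{\nu_i}$. If $|X_i-y_i|<\delta_{\nu_i}$, the functions
$$W_j=\sum_{i\le m_0}w^j_{\nu_i}(\cdot-X_i),\qquad j=1,2,$$
have the following properties:

- they are supported in $B_{R_0+3r_1}$ and bounded by a constant $C_1$;
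- they are non-negative outside $B_{R_0-\gamma/2}$;
- $W_1+W_2\ge c_0>0$ on $\mathcal A$.

The constants $C_1,c_0,\eta$ are fixed from now on.

**Step 3 (the barrier).** There are $x_u$ and $c_u,\delta'>0$ such that $u\ge c_u$ on $B(x_u,2\delta')$. Cover $\overline B_{R_0+3r_1}$ by finitely many balls $B(x_k,\delta')$. Add to the list $(y_i)$ each point $x_k-x_u$, repeated $k_0$ times, and take $a_i=0$ for these new indices. Let $m$ be the total number of points. Take $2\delta_*$ smaller than $\delta'$ and all the $\delta_{\nu_i}$, and take $r_*>R_0+3r_1$ large enough.

Under the assumptions of the lemma, $q\ge k_0c_u-E_0-2$ on $B_{R_0+3r_1}$. On this ball $f=\psi^2$ therefore satisfies
$$\Delta f=2|\nabla\psi|^2+2qf\ge\tau f,\qquad\tau=2(k_0c_u-E_0-2).\tag{14}$$
By choosing $k_0$ we can make $\tau\ge1$ as large as we wish, without changing the constants of Step 2.

**Step 4 (the sign).** Let $T$ be the left side of (8). Since $u=u_1+\Delta u_2$ and $f\in C^2$,
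$$T=\int(W_1f+W_2\Delta f).$$
We have $\Delta f\ge f\ge0$ on the supports of $W_1$ and $W_2$. So Step 2 gives
$$T\ge c_0\int_{\mathcal A}f-2C_1\int_{B_{R_0-\gamma/2}}\Delta f.\tag{15}$$

Choose smooth cutoffs $0\le\zeta_1,\zeta_2\le1$. The first equals $1$ on $B_{R_0-\gamma/2}$ and is supported in $B_{R_0-\eta}$. The second equals $1$ on $B_{R_0-\eta}$ and is supported in $B_{R_0+\eta}$. By (14),
$$\int_{B_{R_0-\gamma/2}}\Delta f\le\int f\Delta\zeta_1\le C_2\int_{B_{R_0-\eta}}f,$$
$$\tau\int_{B_{R_0-\eta}}f\le\int\zeta_2\Delta f=\int f\Delta\zeta_2\le C_3\int_{\mathcal A}f .$$
The constants $C_2,C_3$ do not depend on $\tau$. Inserting these bounds in (15), we find
$$T\ge\Big(\frac{c_0\tau}{C_3}-2C_1C_2\Big)\int_{B_{R_0-\eta}}f .$$
We choose $k_0$ so that the factor in parentheses is at least $1$. Since $B_1\subset B_{R_0-\eta}$, this proves (8). $\square$

### 4.2 Propagation to the active sites

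We now prove **Lemma 3.4**. Write $S(y,s)=\sup_{B(y,s)}\psi^2$. We need two deterministic estimates, which are proved in the Appendix. In both, the potential enters through an integral rather than a supremum.

**Lemma 4.1.** *Let $\psi$ be a real solution of $\Delta\psi=q\psi$ on $\mathbb R^d$, where $q\ge-E_0-2$ is locally Lipschitz. Let $r\ge2$ and suppose that $S(y,r)>0$. Suppose also that $|q(x)|+|\nabla q(x)|\le g(|x-y|)$ a.e. on $B(y,4r)$, with $g\ge1$, and put*
$$K^2=20r^2\int_0^{4r}g(s)\,ds .$$
*Then, for $1/2\le\rho\le r$,*
$$\log\frac{S(y,r)}{S(y,\rho)}\le C\log\frac{4r}\rho\,\Big(K+\log\frac{S(y,4r)}{S(y,r)}\Big).$$

**Lemma 4.2.** *Let $d=2$ and $D=B(x_0,s)$. In a neighbourhood of $\overline D$, let $\psi$ be a real solution of $\Delta\psi=q\psi$ with $q$ Lipschitz. Let $U\ge1$ be a $C^2$ function such that*
$$|q|+|\nabla q|+|\nabla U|+|\Delta U|\le C_0U$$
*there. Then $f=|\nabla\psi|^2+U\psi^2$ satisfies*
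$$\log f(x_0)\le\frac1{|D|}\int_D\log f+C\int_DU(x)\log\frac s{|x-x_0|}\,dx,$$
*where $C$ depends only on $C_0$.*

In the rest of this section $\ell$ is large. Fix $j\in J$. Since $R\le L$, there is an open cube $\Gamma\subset\Lambda_L$ of side $R$ whose closure contains $Q_j$.

**Step 1 (crowded cubes).** Let
$$Z=\sum_{|i-j|\le6r}\Pi(Q_i)\,\mathbf 1_{\{\Pi(Q_i)>\ell^{1/4}\}},\qquad\beta=\tfrac18\log\ell .$$
For a Poisson variable $n$ of mean $\lambda$, the bound $k!\ge(k/e)^k$ gives
$$\mathbb E\exp\big(\beta n\mathbf 1_{\{n>\ell^{1/4}\}}\big)\le1+\sum_{k>\ell^{1/4}}\big(e\lambda\ell^{-1/8}\big)^k\le1+2^{1-\ell^{1/4}} .$$
The sum defining $Z$ has $O(\ell)$ independent terms, so $\mathbb Ee^{\beta Z}\le2$. Hence the event
$$\mathcal G'=\{Z\le8\ell/\log\ell\}$$
fails with probability at most $2e^{-\ell}=2\varepsilon$.

**Step 2 (from radius $r$ to radius $\rho$).** Assume $\mathcal G'$. Let $\psi$ be as in **Lemma 3.4**; we may suppose that $\int_{Q_j}\psi^2>0$. Take any $y\in\Gamma$.

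For $x\in B(y,4r)$ we have $\pi(x)\in B(y,4r)$. So the function $q$ in (5) satisfies, a.e. on this ball,
$$|q(x)|+|\nabla q(x)|\le C\ell^{1/4}+C\sum_{|i-j|\le6r}\Pi(Q_i)\,\mathbf 1_{\{\Pi(Q_i)>\ell^{1/4}\}}\mathbf 1_{\{|\pi(x)-i|\le r_1+\sqrt d\}} .$$
The ball $B(y,4r)$ meets a bounded number of reflected copies of $\Lambda_L$. For each $i$, the radii $|x-y|$ at which the last indicator is non-zero thus lie in a bounded number of intervals of bounded length. Since $r\le C\ell^{1/2}$, we can apply **Lemma 4.1** with a function $g$ satisfying
$$\int_0^{4r}g\le C(r\ell^{1/4}+Z)\le\frac{C\ell}{\log\ell},\qquad\text{so that}\qquad K\le\frac{C\ell^{\frac1d+\frac12}}{\sqrt{\log\ell}} .$$

Moreover, $\int_{Q_j}\psi^2\le S(y,r)$. By (6) and (10),
$$S(y,4r)\le C\int_{B(j,6r)}\psi^2\le CR^{d+1}S(y,r).$$
We conclude that, for $y\in\Gamma$ and $1/2\le\rho\le r$,
$$\log\frac{S(y,r)}{S(y,\rho)}\le C\log\frac{4r}{\rho}\cdot\frac{\ell^{\frac1d+\frac12}}{\sqrt{\log\ell}} .\tag{16}$$

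**Step 3 (the case $d\ge3$).** At least $cR^d$ sites satisfy $B(z,r_*)\subset\Gamma$. The event $\mathcal G''$ that one of them is active fails with probability at most $e^{-c_1R^d}$, for a constant $c_1>0$ depending only on $d,k_*,p_*$. This is our choice of $c_1$, and it gives $\mathbb P((\mathcal G'')^c)\le\varepsilon$. We put $\mathcal G_j=\mathcal G'\cap\mathcal G''$.

On $\mathcal G_j$, apply (16) with $y$ equal to such an active site $z$ and with $\rho=1/2$. Together with (6), this gives
$$\int_{Q_j}\psi^2\le S(z,r)\le\exp\big(C\ell^{5/6}\log\ell\big)\int_{B(z,1)}\psi^2 .$$
For large $\ell$ the exponential is at most $e^{\kappa\ell}$, which proves (11).

**Step 4 (regular discs for $d=2$).** In the plane, (16) with $\rho=1/2$ is too weak. We therefore stop at an intermediate radius. Let $M$ be a multiple of $10$, to be chosen in terms of $\kappa$, and put $\rho=R/M$. The constants $C,c,c_2,c_3,C_4$ below do not depend on $M$, while the lower bound on $\ell$ may.

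The square $\Gamma$ contains $(M/10)^2$ disjoint discs $B(y,5\rho)$. We call such a disc *regular* if the following two conditions hold.

i) At least $c_2\rho^2$ active sites satisfy $B(z,r_*)\subset B(y,\rho)$.

ii) For every $w\in\mathbb Z^2\cap B(y,2\rho)$,
$$G(w):=\sum_{X\in\Pi\cap B(y,5\rho)}\log\frac{20\rho}{1+|X-w|}\le C_4\rho^2 .$$

For small $c_2$, the binomial tail bound shows that i) fails with probability at most $e^{-c\rho^2}$. For ii), the Laplace functional of $\Pi$ gives
$$\mathbb Ee^{G(w)}\le\exp\Big(\lambda\int_{B(y,5\rho)}\frac{20\rho}{1+|x-w|}\,dx\Big)\le e^{C\rho^2}.$$
We take $C_4$ large and use a union bound over $w$. A disc then fails to be regular with probability at most $e^{-c_3\rho^2}$.

Regularity depends only on the points in the disc. So the event $\mathcal G''$ that some disc is regular fails with probability at most $e^{-c_3R^2/100}$. We choose $c_1=c_3/100$, and again put $\mathcal G_j=\mathcal G'\cap\mathcal G''$. Then $\mathbb P(\mathcal G_j^c)\le3\varepsilon$.

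**Step 5 (conclusion for $d=2$).** Assume $\mathcal G_j$, and let $B(y,5\rho)$ be regular. Put
$$\varphi(x)=(1+|x|^2)^{-2},\qquad U=1+\sum_{X\in\Pi\cap B(y,5\rho)}\varphi(\cdot-X).$$
We have $|\nabla\varphi|+|\Delta\varphi|\le C\varphi$ and $B(y,5\rho)\subset\Lambda_L$. For $\rho\ge r_1$, the hypothesis of **Lemma 4.2** therefore holds on $B(y,4\rho)$.

Each term of $G(w)$ is at least $\log(5/2)$. By ii), the disc contains at most $C\rho^2$ points, so $U\le C\rho^2$. Let $f=|\nabla\psi|^2+U\psi^2$. By (6),
$$f(x)\le C\rho^4S(x,1/4)\qquad\text{for }x\in B(y,3\rho).\tag{17}$$

Choose $x_0\in\overline B(y,\rho)$ with $\psi(x_0)^2=S(y,\rho)$. Let $D=B(x_0,2\rho)$, so that $B(y,\rho)\subset D\subset B(y,3\rho)$. Take $w\in\mathbb Z^2$ with $|w-x_0|\le1$. The triangle inequality gives
$$\frac{2\rho}{|x-x_0|}\le\frac{20\rho}{1+|X-w|}\,(1+|x-X|)\Big(1+\frac1{|x-x_0|}\Big).$$
We take logarithms, integrate over $D$ against $\varphi(x-X)$, and sum over $X$. This yields
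$$\int_DU(x)\log\frac{2\rho}{|x-x_0|}\,dx\le C\rho^2+CG(w)\le C\rho^2 .$$

By (17), $f\le T:=C\rho^4S(y,4\rho)$ on $D$. Since $f(x_0)\ge S(y,\rho)$, **Lemma 4.2** gives
$$\frac1{|D|}\int_D\log\frac Tf\le C\rho^2+\log\frac{S(y,4\rho)}{S(y,\rho)}=:A .$$
The integrand is non-negative. By i), the disjoint discs $B(z,1/4)$ around the active sites fill a fixed positive proportion of $D$. One of them therefore contains a point $x$ with $f(x)\ge Te^{-CA}$. By (17) and (6), we also have $f(x)\le C\rho^4\int_{B(z,1)}\psi^2$. Hence
$$S(y,4\rho)\le Ce^{CA}\int_{B(z,1)}\psi^2 .$$

Finally, $4\rho\le r$, and
$$\int_{Q_j}\psi^2\le S(y,r)\le\frac{S(y,r)}{S(y,\rho)}\,S(y,4\rho).$$
Combining these bounds with (16), we obtain
$$\log\frac{\int_{Q_j}\psi^2}{\int_{B(z,1)}\psi^2}\le C\rho^2+C\log\frac{S(y,r)}{S(y,\rho)}\le\frac{C\ell}{M^2}+\frac{C\ell\log M}{\sqrt{\log\ell}} .$$
We first choose $M$ large and then $\ell$ large, so that the right side is at most $\kappa\ell$. This proves (11). $\square$

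## 5 Appendix

**Proof of Lemma 4.1.**

*Step 1.* For $t\le T:=\log(4r)$ and $\theta\in\mathbb S^{d-1}$, put
$$v(t,\theta)=e^{(d-2)t/2}\psi(y+e^t\theta),\qquad P(t,\theta)=e^{2t}q(y+e^t\theta).$$
Primes denote derivatives in $t$, and norms are those of $L^2(\mathbb S^{d-1})$. The equation becomes
$$v''=(A+P)v,\qquad A=-\Delta_{\mathbb S^{d-1}}+\tfrac14(d-2)^2 .$$
We have $|P'|\le\mu(t):=(2e^{2t}+e^{3t})g(e^t)$ a.e., and
$$\int_{-\infty}^T\mu=\int_0^{4r}(2s+s^2)g(s)\,ds\le K^2 .$$

Let $h=\|v\|^2$ and $\mathcal E=\|v'\|^2-\langle(A+P)v,v\rangle$. Then $\mathcal E(-\infty)=0$ and $\mathcal E'=-\langle P'v,v\rangle$. Where $h>0$, define the frequency $n=h'/(2h)$. The Cauchy–Schwarz inequality gives
$$n'=\frac{2\|v'\|^2-\mathcal E}h-2n^2\ge-\frac{\mathcal E}h\ge-\int_{-\infty}^t\mu(s)\frac{h(s)}{h(t)}\,ds.\tag{18}$$

*Step 2.* Let $\bar h(t)=\sup_{s\le t}h(s)$. Suppose that $t_0\le\log(2r)$ satisfies $h(t_0)=\bar h(t_0)>0$ and $n(t_0)\ge2K$. As long as $n\ge K$ on $[t_0,t]$, we have
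$$h(s)\le h(t)\,e^{-2K(t-\max(s,t_0))}\qquad\text{for all }s\le t .$$
Integrating (18) and using Fubini's theorem, we get
$$n(t)\ge n(t_0)-\frac1{2K}\int_{-\infty}^T\mu\ge n(t_0)-\frac K2\ge\frac34n(t_0)>K .$$
By continuity this holds on all of $[t_0,T]$. In particular, $h=\bar h$ on that interval. Integrating $n$ over $[\log(2r),T]$ and using $\frac32\log2>1$, we obtain
$$n(t_0)\le\log\frac{\bar h(T)}{\bar h(\log2r)} .$$

Let $n_*$ be the maximum of $2K$ and this last logarithm. The function $\bar h$ is locally Lipschitz. It is locally constant where $h<\bar h$, and $\bar h'=h'$ a.e. where $h=\bar h$. Hence $\bar h'\le2n_*\bar h$ a.e. on $(-\infty,\log2r]$, and so
$$\bar h(\log2r)\le(2r/\rho)^{2n_*}\,\bar h(\log\rho).\tag{19}$$

*Step 3.* By the definition of $h$, we have $\bar h(\log s)\le Cs^{d-2}S(y,s)$. By (6),
$$S(y,r)\le C\int_{B(y,2r)}\psi^2=C\int_0^{2r}s\,h(\log s)\,ds\le Cr^2\,\bar h(\log2r).$$
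It follows that
$$n_*\le2K+\log\frac{Cr^dS(y,4r)}{S(y,r)},$$
and (19) gives $S(y,r)\le Cr^d(2r/\rho)^{2n_*}S(y,\rho)$. Since $K\ge r$, the terms $\log(Cr^d)$ are bounded by $CK$. This proves the lemma. $\square$

**Proof of Lemma 4.2.** For $\eta>0$ put
$$P=|\nabla\psi|^2,\qquad Q=U\psi^2+\eta,\qquad f_\eta=P+Q .$$
This function is positive and lies in $W^{2,p}$ for every finite $p$. In dimension two, the traceless part of $\nabla^2\psi$ has eigenvalues $\pm a$ with $a\ge0$. It therefore multiplies the length of every vector by $a$. We compute
$$\tfrac12\Delta f_\eta=|\nabla^2\psi|^2+qP+\psi\nabla q\cdot\nabla\psi+UP+Uq\psi^2+2\psi\nabla U\cdot\nabla\psi+\tfrac12\psi^2\Delta U,$$
$$\tfrac12\nabla f_\eta=\nabla^2\psi\,\nabla\psi+U\psi\nabla\psi+\tfrac12\psi^2\nabla U .$$
The assumption on $U$ and the equation $\Delta\psi=q\psi$ give
$$\tfrac12\Delta f_\eta\ge2a^2-CUf_\eta,\qquad\tfrac12|\nabla f_\eta|\le a\sqrt P+C\sqrt{UQf_\eta}.$$
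Consequently, almost everywhere,
$$\tfrac14f_\eta^2\,\Delta\log f_\eta=\tfrac14f_\eta\Delta f_\eta-\tfrac14|\nabla f_\eta|^2\ge a^2Q-Ca\sqrt Q\sqrt U\,f_\eta-CUf_\eta^2\ge-CUf_\eta^2 .$$
Thus $\Delta\log f_\eta\ge-CU$.

By Green's formula, the value of $\log f_\eta$ at $x_0$ equals its mean over $D$ minus $\int_Dk\,\Delta\log f_\eta$, where
$$0\le k(x)\le\frac1{2\pi}\log\frac s{|x-x_0|}.$$
This proves the inequality for $f_\eta$. We let $\eta\downarrow0$ and conclude by monotone convergence. $\square$

## References

[1] V. Bally, L. Caramellino, G. Poly: Regularization lemmas and convergence in total variation. *Electron. J. Probab.* **25** (2020).

[2] V. Bally, E. Clément: Integration by parts formula and applications to equations with jumps. *Probab. Theory Related Fields* **151**, 613–657 (2011).

[3] K. Bichteler, J.-B. Gravereaux, J. Jacod: *Malliavin Calculus for Processes with Jumps*. Gordon and Breach (1987).

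[4] J. Bourgain, C. Kenig: On localization in the continuous Anderson–Bernoulli model in higher dimension. *Invent. Math.* **161**, 389–426 (2005).

[5] J. Bourgain, A. Klein: Bounds on the density of states for Schrödinger operators. *Invent. Math.* **194**, 41–72 (2013).

[6] J.-M. Combes, P. D. Hislop: Localization for some continuous, random Hamiltonians in $d$-dimensions. *J. Funct. Anal.* **124**, 149–180 (1994).

[7] J.-M. Combes, P. D. Hislop, F. Klopp: An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schrödinger operators. *Duke Math. J.* **140**, 469–498 (2007).

[8] R.-T. Dong: Nodal sets of eigenfunctions on Riemann surfaces. *J. Differential Geom.* **36**, 493–506 (1992).

[9] N. Garofalo, F.-H. Lin: Monotonicity properties of variational integrals, $A_p$ weights and unique continuation. *Indiana Univ. Math. J.* **35**, 245–268 (1986).

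[10] F. Germinet, P. D. Hislop, A. Klein: Localization for Schrödinger operators with Poisson random potential. *J. Eur. Math. Soc.* **9**, 577–607 (2007).

[11] F. Germinet, A. Klein: A comprehensive proof of localization for continuous Anderson models with singular random potentials. *J. Eur. Math. Soc.* **15**, 53–143 (2013).

[12] D. Gilbarg, N. S. Trudinger: *Elliptic Partial Differential Equations of Second Order*. Springer (2001).

[13] D. Hundertmark, R. Killip, S. Nakamura, P. Stollmann, I. Veselić: Bounds on the spectral shift function and the density of states. *Comm. Math. Phys.* **262**, 489–503 (2006).

[14] F. Klopp: Localization for some continuous random Schrödinger operators. *Comm. Math. Phys.* **167**, 553–569 (1995).

[15] F. Klopp, M. Loss, S. Nakamura, G. Stolz: Localization for the random displacement model. *Duke Math. J.* **161**, 587–621 (2012).

[16] G. Last, M. Penrose: *Lectures on the Poisson Process*. Cambridge University Press (2017).

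[17] H. Leschke, P. Müller, S. Warzel: A survey of rigorous results on random Schrödinger operators for amorphous solids. *Markov Process. Related Fields* **9**, 729–760 (2003).

[18] I. Nakić, M. Täufer, M. Tautenhahn, I. Veselić: Scale-free unique continuation principle for spectral projectors, eigenvalue-lifting and Wegner estimates for random Schrödinger operators. *Anal. PDE* **11**, 1049–1081 (2018).

[19] L. Pastur, A. Figotin: *Spectra of Random and Almost-Periodic Operators*. Springer (1992).

[20] Y. Qin: Approximation schemes for McKean-Vlasov and Boltzmann type equations (error analysis in total variation distance). arXiv preprint (2022).

[21] C. Rojas-Molina, I. Veselić: Scale-free unique continuation estimates and applications to random Schrödinger operators. *Comm. Math. Phys.* **320**, 245–274 (2013).

[22] G. Stolz: Localization for random Schrödinger operators with Poisson potential. *Ann. Inst. H. Poincaré Phys. Théor.* **63**, 297–314 (1995).

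[23] A. Tip: Absolute continuity of the integrated density of states of the quantum Lorentz gas for a class of repulsive potentials. *J. Phys. A* **27**, 1057–1069 (1994).

[24] F. Wegner: Bounds on the density of states in disordered systems. *Z. Phys. B* **44**, 9–15 (1981).
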